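\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\zs}{\zeta_\star}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\maj}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\Cen}{\mathsf{Center}}
\newcommand{\Mean}{\mathsf{Mean}}

\title{The Depth--Width Tradeoff for Parallel Log-Concave Sampling}
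\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sampler for a smooth, strongly log-concave distribution on $\R^d$ is allowed $\lceil c\log d\rceil$ rounds of parallel gradient queries. How many queries does it need in each round? For every fixed condition number $\kappa>1$, we show that the answer changes at
\[
\zs(\kappa)=\Big(2\log\tfrac{\sqrt\kappa}{\sqrt\kappa-1}\Big)^{-1}.
\]
If $c<\zs$, the optimal width at constant total variation error is $\exp(\Theta(d^{1-c/\zs}))$. If $c>\zs$, width $\exp(O(\sqrt{\log d}\,\log\log d))$ suffices. For $\kappa\ge2$, the serial lower bound of Zou and Wang then shows that the optimal width is $\exp((\log d)^{1/2+o(1)})$. Thus the width drops from stretched-exponential to subpolynomial at a single value of $c$. This answers questions of Dogariu on the location of the threshold, the shape of the tradeoff, and the possibility of subpolynomial width at logarithmic depth.
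\end{abstract}

\tableofcontents

\section{Introduction}

What does a parallel sampler gain from one more round of queries? For well-conditioned log-concave targets, a large multiple of $\log d$ rounds permits batches of polynomial size \cite{ZS25}. Dogariu \cite{Dog26} showed that a small multiple forces batches of stretched-exponential size. These results leave open both the point of transition and the batch size needed on either side of it.

We locate the transition and give nearly matching bounds on both sides. Before the transition, the logarithm of the optimal batch size is of order $d(1-\kappa^{-1/2})^{2T}$, where $T$ is the number of rounds. After it, the sampler needs only $\exp((\log d)^{1/2+o(1)})$ queries in total, which is the cost of sampling with no limit on rounds.

\paragraph{Problem setting.}
The target is $\pi\propto e^{-V}$ on $\R^d$. As in the upper bounds discussed in \cite{Dog26}, the sampler knows the mode and the curvature bounds. We may therefore normalize as follows.

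\begin{assumption}\label{ass}
The potential $V$ is $1$-strongly convex with $\kappa$-Lipschitz gradient, and $V(0)=0$, $\nabla V(0)=0$.
\end{assumption}

\paragraph{Parallel oracle model.}
A sampler of \emph{depth} $T$ and \emph{width} $Q$ submits $T$ successive batches of at most $Q$ points. It sees $(V,\nabla V)$ at every point of a batch before it chooses the next batch. Randomness and computation are free. Its error is the total variation (TV) distance between its output law and $\pi$, in the worst case over Assumption~\ref{ass}.

\paragraph{Previous bounds.}
The following was known at logarithmic depth.

\begin{theorem}[\cite{Dog26,ZS25}]\label{thm:old}
Fix $\kappa>1$. There is $\zeta(\kappa)>0$ such that, for $0<c<\zeta(\kappa)$, depth $\lceil c\log d\rceil$ and error $0.99$ require width $\exp(\Omega(d^{1-c/\zeta(\kappa)}))$. Depth $O(\kappa(1+\log\kappa)\log d)$ and width $O_\kappa(d\log d)$ suffice for error $0.01$ when $d$ is large.
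\end{theorem}

The coefficient $\zeta(\kappa)$ stays bounded as $\kappa\to\infty$. Dogariu asked for the true threshold and its growth in $\kappa$, whether a sampler can attain the stretched-exponential law, and whether width $d^{o(1)}$ is possible at logarithmic depth.

\paragraph{The optimal width on both sides of the threshold.}
Put
\[
\rho:=1-\kappa^{-1/2},\qquad \zs=\zs(\kappa):=\frac1{2\log(1/\rho)} .
\]
Then $d\rho^{2c\log d}=d^{1-c/\zs}$, and $\zs\sim\sqrt\kappa/2$ as $\kappa\to\infty$.

\begin{theorem}\label{thm:main}
Fix $\kappa>1$ and $c>0$, and let $T=\lceil c\log d\rceil$. The following hold as $d\to\infty$, with implied constants depending only on $\kappa$ and $c$.
\begin{enumerate}
\item[(i)] If $c>\zs$, there is a sampler with depth $T$, width $\exp(O(\sqrt{\log d}\,\log\log d))$ and error $o(1)$.
\item[(ii)] If $c<\zs$, there is a sampler with depth $T$, width $\exp(O(d^{1-c/\zs}))$ and error $o(1)$.
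\item[(iii)] If $c<\zs$, every sampler with depth $T$ and error at most $0.99$ has width $\exp(\Omega(d^{1-c/\zs}))$.
\end{enumerate}
The samplers use only gradients. The lower bound holds for $C^\infty$ potentials and queries that return all derivatives.
\end{theorem}

Zou and Wang \cite[Theorem 1]{ZW26} prove that, for $\kappa=2$, error $1/10$ requires at least $\exp(\Omega(\sqrt{\log d/\log\log d}))$ first-order queries in total, at any depth. Dividing this by $T$ gives a lower bound for the width in (i).

\begin{corollary}
Let $Q_\star$ be the least width of a first-order sampler with depth $\lceil c\log d\rceil$ and error $1/10$. Then
\[
Q_\star=\begin{cases}
\exp\big(\Theta(d^{1-c/\zs})\big), & 0<c<\zs,\quad \kappa>1,\\[2pt]
\exp\big((\log d)^{1/2+o(1)}\big), & c>\zs,\quad \kappa\ge2 .
\end{cases}
\]
\end{corollary}

In particular, every width between $\exp((\log d)^{0.51})$ and $\exp(d^{o(1)})$ has the same optimal depth $(\zs+o(1))\log d$. For centered Gaussians the optimal width is a positive power of $d$ on a whole interval of values of $c$ \cite{Dog26}. For general targets there is no such interval.

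\paragraph{Open questions.}
We do not determine the width at $c=\zs$, where Theorem~\ref{thm:main} gives only the upper bound $\exp(d^{o(1)})$. Above the threshold, the bounds on $\log Q_\star$ differ by a factor of order $(\log\log d)^{3/2}$. We also keep $\kappa$ fixed throughout, and we make no claim about running time.

\subsection{Related work}

\paragraph{Parallel sampling.}
Picard iteration on a trajectory underlies the samplers of \cite{SL19,ACV24,ZS25}. We also iterate on a trajectory, but we design the dynamics so that momentum can be used in that iteration. Our chain is a variant of the proximal sampler \cite{LST21}. Its memory kernel is a sum of geometrically spaced exponentials, a device familiar from simulations of fractional dynamics \cite{Goy09}. Round lower bounds at exponentially small error are studied in \cite{ZWS25}.

\paragraph{Total query complexity.}
OpenAI \cite{Ope26} showed that $d^{o(1)}$ queries suffice for $\kappa=2$; the smoothed Picard method of \cite{CCLZ26} is a precursor. Zhou and Suzuki \cite{ZS26} proved a superpolylogarithmic lower bound. Zou and Wang \cite{ZW26} improved both sides, with upper bound $\exp(O(\sqrt{\log d\log\log d}))$. These theorems do not bound the depth.

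Our Proposition~\ref{prop:local} is a parallel version of the local samplers of \cite{Ope26,ZW26}, and its query count is no improvement on \cite{ZW26}. From \cite{Ope26} we take the tensor estimates, the use of a measure-preserving motion to compute a mean with Gaussian error, and the absorption of that error in later calls. Repeated independent evaluation of unknown centers appears in \cite{ZW26}. We give a full proof because we also need a small depth and a Lipschitz bound.

\paragraph{Optimization and zero-chains.}
The rate $\rho$ is attained in smooth strongly convex minimization by the methods of \cite{VFL18,TD23}. Drori and Taylor \cite{DT22} proved it optimal with a zero-chain. Our hard instance is a robust chain of this kind. The offsets, random directions and radial wall come from lower bounds for parallel optimization \cite{Nem94,BJLLS19,DG20}. The comparison of the target with a Gaussian follows \cite{Dog26}.

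\subsection{Statement of AI usage}
This paper was written by an AI system. The proofs have not been formally verified.

\section{Proof ideas and intuition}

\paragraph{Lower bound.}
We use half of the coordinates as a switch, which is off near the mode and on at a typical sample. When it is on, the other half sees a hard minimization problem whose solution has size of order $\sqrt d\rho^j$ in the $j$th hidden direction. A batch of $Q$ points of norm $O(\sqrt d)$ reaches only about $\sqrt{\log Q}$ in an unknown direction. So the sampler learns one direction per round as long as $\sqrt d\rho^T\gg\sqrt{\log Q}$.

\paragraph{Acceleration along a trajectory.}
Write $V=\frac12|x|^2+U$. The trajectory of a Langevin-type chain solves an equation $y+H\nabla U(y)=b$, where $H$ is a triangular matrix acting on time. If $H$ were symmetric with spectrum in $[0,1]$, this would be a convex minimization problem with condition number $\kappa$. We split the state into $n$ summands that move at geometrically spaced speeds. At any given frequency only a few of them are out of phase, so $H$ is within $O(1/n)$ of a symmetric matrix. An optimal gradient method then converges at nearly the rate $\rho$.

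\paragraph{Above the threshold.}
For the width to be subpolynomial, the chain must take long and very accurate steps. Each such step costs many rounds. We therefore evaluate the accurate steps only occasionally, at an anchor trajectory, and use gradient differences in between, as in variance-reduced optimization \cite{JZ13}. The resulting errors are nearly martingale differences in time, and $H$ averages them out.

\paragraph{Below the threshold.}
Acceleration gives samples with Wasserstein error $O(\sqrt d\rho^T)$, but we do not know their density. We use them as training data instead. The class of slightly smoothed scores has a small net, so regression finds an explicit law whose relative entropy from the smoothed target is $O(d\rho^{2T})$. Importance resampling from that law takes $O(1)$ more rounds and $\exp(O(d\rho^{2T}))$ points.

\section{Setting}

\subsection{Notation}
Let $\Lambda=\log d$ and $L=\kappa-1$. Assumption~\ref{ass} says that $V=\frac12|x|^2+U$ with $U\in\cU$, the class of convex functions with $L$-Lipschitz gradient and $U(0)=0$, $\nabla U(0)=0$. We write $|\cdot|$ for the Euclidean norm of a vector or tensor, $\|\cdot\|$ for the operator norm, $\|X\|_2=(\E|X|^2)^{1/2}$, and $R(x)=\sqrt d+|x|$. The distances $\TV$ and $W_2$ between random vectors refer to their laws. The letter $G$ denotes an independent standard Gaussian. Constants $C$ depend only on $\kappa$ and $c$, and $d$ is sufficiently large. Other symbols are local to their section.

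\subsection{Query model}
\begin{definition}
A sampler of depth $T$ and width $Q$ consists of a random seed and $T+1$ measurable maps. For $i\le T$, the $i$th map sends the seed and the earlier replies to $Q$ points of $\R^d$. The last map sends the seed and all replies to the output. The reply at $x$ is $(V(x),\nabla V(x))$ for a first-order sampler, and the family of all derivatives of $V$ at $x$ for an $\infty$-order sampler.
\end{definition}

\subsection{Gaussian conditioning}
We recall standard facts; see \cite{BGL14}. Let $\mu\propto e^{-F}$ on $\R^D$, where $F$ is $v^{-1}$-strongly convex. Then $\mu$ has Poincar\'e constant at most $v$, Gaussian concentration, and second moment at most $vD$ about its mode. For $\mu'\propto e^{-F'}$, the Talagrand and log-Sobolev inequalities give
\begin{equation}\label{eq:lsi}
W_2^2(\mu',\mu)\le 2v\KL(\mu'\|\mu)\le v^2\,\E_{\mu'}|\nabla F-\nabla F'|^2 .
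\end{equation}

For $0<v\le1$ define
\[
\pi_{x,v}(dz)\propto e^{-U(z)-|z-x|^2/2v}dz,\qquad U_v(x)=-\log\E e^{-U(x+\sqrt vG)},\qquad m_v=\nabla U_v .
\]
The function $U_v$ is smooth and convex, with $L$-Lipschitz gradient. Let $X\sim\pi_{x,v}$ and $X'\sim\pi_{x',v}$. Integration by parts and \eqref{eq:lsi} give
\begin{gather}
m_v(x)=\E\nabla U(X)=(x-\E X)/v,\label{eq:mean}\\
W_2(X,X')\le|x-x'|,\qquad W_2(X-x,X'-x')\le Lv|x-x'|,\label{eq:stab}\\
\|X-x\|_2\le C\sqrt v\,R(x),\qquad W_2\big(X,\cN(x-v\nabla U(x),vI)\big)\le Cv^{3/2}R(x).\label{eq:euler}
\end{gather}
In particular, $|m_v(x)-\nabla U(x)|\le C\sqrt vR(x)$ and $|m_v(x)|\le CR(x)$.

For $0<\eta<1$, let $\mu_\eta(dy)\propto e^{-U_\eta(y)-|y|^2/2(1-\eta)}dy$. This is the law of $(1-\eta)X+\sqrt{\eta(1-\eta)}\,G$ for $X\sim\pi$. It is $1$-strongly log-concave, its second moment is at most $d$, and $\int\pi_{y,\eta}\,\mu_\eta(dy)=\pi$.

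Finally, Pinsker's inequality for translates of a Gaussian and of $\pi$ gives
\begin{equation}\label{eq:smooth}
\TV(Y+sG,Y'+sG)\le W_2(Y,Y')/s,\qquad \TV(X+sG,X)\le s\sqrt{\kappa d}\quad(X\sim\pi).
\end{equation}

\section{Lower bound}

\subsection{Hard instances}\label{sec:hard}
Write points of $\R^d$ as $(x,y)\in\R^{\lfloor d/2\rfloor}\times\R^{\lceil d/2\rceil}$. Let $\eps>0$ be small in terms of $\kappa$, and put
\[
r=T+1,\qquad t=\sqrt\kappa,\qquad \Delta=\eps\sqrt d\,\rho^r,\qquad \tau=\eps\Delta,\qquad \delta=\frac{L^2}{32\kappa^2}.
\]
We assume $\tau\ge4$, which forces $r=O(\Lambda)$. For $1\le j\le r+1$ let
\[
a_j=\Delta(\rho^{j-r-1}-1),\qquad b_j=\sum_{i=j}^r\Big(\frac{t(t-1)}La_i^2+\kappa\tau a_i\Big).
\]
Given orthonormal $u_1,\dots,u_r\in\R^{\lceil d/2\rceil}$, write $y_j=\ip{u_j}{y}$ and $y_{r+1}=0$. Define
\begin{gather*}
\ell_0(y)=\sqrt d\,(|y|-3\sqrt d),\qquad \ell_j(y)=b_j-\sum_{i<j}a_iy_i-ta_jy_j\quad(1\le j\le r+1),\\
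h_i(x,y)=\max\Big\{0,\ \tfrac12|x|^2-\delta d+\max_{0\le j\le i}\ell_j(y)\Big\}\quad(1\le i\le r+1).
\end{gather*}
For convex $h$, let $\widetilde h(z)=\min_p\{h(p)+\frac L2|z-p|^2\}$ be its Moreau envelope. We call the minimizer the proximal point. Set $U^{(i)}=\widetilde h_i*\varphi$, where $\varphi$ is a smooth even probability density supported in the unit ball. The hard instance is $U^{(r+1)}$, and $U^{(i)}$ depends only on the $u_j$ with $j\le i$.

Call $(x,y)$ \emph{$i$-unaligned} if $|y_j|\le\tau|y|/(12\sqrt d)$ for all $i\le j\le r$. The next lemma is proved in Appendix~\ref{app:lower}.

\begin{lemma}[Properties of the hard instances]\label{lem:hard}
\leavevmode
\begin{enumerate}
\item[(i)] Each $U^{(i)}$ lies in $\cU\cap C^\infty$.
\item[(ii)] For $i\le r$, we have $U^{(r+1)}=U^{(i)}$ near every $i$-unaligned point.
\item[(iii)] The target given by $U^{(r+1)}$ puts mass at most $Cre^{-\tau^2/C}$ on $r$-unaligned points.
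\end{enumerate}
\end{lemma}

\subsection{Derivation of the lower bound}
\begin{proposition}\label{prop:lower}
Every $\infty$-order sampler with depth $T$ and width $Q$ has error at least
\[
1-CQT^2\exp(-d\rho^{2T}/C)
\]
on some $C^\infty$ potential satisfying Assumption~\ref{ass}. Here $C$ depends only on $\kappa$.
\end{proposition}
\begin{proof}
We have $\tau^2=\eps^4\rho^2d\rho^{2T}$, so the claim is trivial if $\tau<4$. Otherwise draw $(u_1,\dots,u_r)$ uniformly. Consider the auxiliary run in which round $i$ is answered using $U^{(i)}$. Its queries in round $i$ are determined by the seed and $u_1,\dots,u_{i-1}$. Given these, each $u_j$ with $j\ge i$ is uniform on the unit sphere of a subspace of dimension at least $d/4$. By the spherical cap bound, each of these queries is $i$-unaligned except with probability $2re^{-\tau^2/1152}$. The same bound applies to the output with $i=r$.

Suppose none of these exceptions occurs. By Lemma~\ref{lem:hard}(ii) and induction on rounds, the run on $U^{(r+1)}$ with the same seed coincides with the auxiliary run. Its output is then $r$-unaligned. Now compare with Lemma~\ref{lem:hard}(iii) and average over the frame.
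\end{proof}

Taking $T=\lceil c\log d\rceil$ proves Theorem~\ref{thm:main}(iii).

\section{Upper bounds}

\subsection{Two tools at small variance}
The following results are proved in Appendix~\ref{app:upper}.

\begin{proposition}[Parallel local sampler]\label{prop:local}
There is $A=A(\kappa)$ with the following property. Let $\sqrt\Lambda\log\Lambda\le\ell\le\Lambda/A$ and $\eta=e^{-A\ell}$. There is a procedure $\Phi(x,\omega)$, with random seed $\omega$, that makes $e^{O(\ell)}$ gradient queries in $O(\Lambda/\ell)$ rounds and satisfies, for every $U\in\cU$:
\begin{enumerate}
\item[(i)] $W_2(\Phi(x,\omega),\pi_{x,\eta})\le d^{-10}R(x)$ for every $x$;
\item[(ii)] $x\mapsto\Phi(x,\omega)-x$ is $\eta^{3/4}$-Lipschitz for every $\omega$.
\end{enumerate}
\end{proposition}

If $Y\sim\mu_\eta$, then $W_2(\Phi(Y,\omega),\pi)\le d^{-9}$. By \eqref{eq:smooth}, it is therefore enough to sample $\mu_\eta$:
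\begin{equation}\label{eq:finish}
\TV\big(\Phi(Y,\omega)+G/d,\ \pi\big)\le\TV(Y,\mu_\eta)+o(1)\qquad\text{for every random }Y .
\end{equation}

\begin{lemma}[A net for smoothed scores]\label{lem:net}
For $0<\eta\le1/2$ there is a finite set $\mathcal F\subset\cU$ with $\log|\mathcal F|\le\exp(\Lambda^C/\eta)$ such that every $U\in\cU$ has some $U'\in\mathcal F$ with $\E_{\mu_\eta}|\nabla U_\eta-\nabla U'_\eta|\le1$.
\end{lemma}

\subsection{A Gibbs chain with many speeds}
Fix an integer $n\ge2$ and $h\in(0,1]$. For $1\le j\le n$ put
\[
\eps_j=2^{-j}h,\qquad r_j=1-\eps_j,\qquad \eta=\frac1n\sum_j\eps_j,\qquad N=2\lceil4(n+\Lambda)/\eps_n\rceil .
\]
Take independent $w_j\sim\cN(0,r_jI/n)$ and $z_j\sim\cN(0,\eps_jI/n)$. Write $y=\sum_jw_j$ and $X=y+\sum_jz_j$, and tilt the joint law by $e^{-U(X)}$. Under the tilted law, $X\sim\pi$ and $y\sim\mu_\eta$.

A Gibbs step resamples $z$ given $w$, and then $w$ given $w+z$. Given $w$, the law of $X$ is $\pi_{y,\eta}$, and the remaining conditional laws are Gaussian. So the step has the form
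\begin{equation}\label{eq:gibbs}
w_j^+=r_j\Big(w_j+\frac{\eps_j}{n\eta}(X-y)\Big)+\chi_j,\qquad X\sim\pi_{y,\eta},
\end{equation}
where $(\chi_j)_j$ is an independent centered Gaussian vector whose law does not depend on $U$.

Run \eqref{eq:gibbs} from $w=0$. At time $t$, replace the exact draw by $\Phi(y_t,\omega_t)$, where $\Phi$ is some random map and the seeds $\omega_t$ are independent. Put $g_t(y)=(y_t-\Phi(y_t,\omega_t))/\eta$. The trajectory $y^\star=(y^\star_1,\dots,y^\star_N)$ solves
\begin{equation}\label{eq:fixed}
y^\star+Hg(y^\star)=\Xi,\qquad H_{ts}=\mathbf 1_{t>s}\,\frac1n\sum_j\eps_jr_j^{t-s}.
\end{equation}
Here $\Xi_t$ is a known linear combination of the noises $\chi$ drawn before time $t$.

\begin{lemma}\label{lem:chain}
\leavevmode
\begin{enumerate}
\item[(i)] We have $\|H\|\le1$ and $\sum_tH_{ts}^2\le\eta$ for each $s$. There is a symmetric matrix $S$ with $n^{-1}I\preceq S\preceq I$ and $\|H-S\|\le6/n$.
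\item[(ii)] Suppose $W_2(\Phi(y,\omega),\pi_{y,\eta})\le\eps_nd^{-2}R(y)$ for all $y$. Then $\|y^\star_t\|_2\le C2^{n/2}\sqrt d$ for all $t$, and $W_2(y^\star_t,\mu_\eta)\le1/d$ for $t>N/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The entries of $H$ lie in $[0,\eta]$, and its row and column sums are at most $1$. This gives the first two bounds. The matrix is a finite section of the convolution on $\ell^2(\mathbb Z)$ with symbol
\[
\frac1n\sum_j\frac{\eps_jr_jz}{1-r_jz},\qquad |z|=1 .
\]
The real part lies in $[-1/n,1]$. With $u=|1-z|$, the imaginary part of the $j$th summand has modulus at most
\[
\frac{\eps_jr_ju}{\eps_j^2+r_ju^2}\le\min\{u/\eps_j,\ \eps_j/u\}.
\]
These numbers sum to at most $4$. So the skew part of $H$ has norm at most $4/n$, and the symmetric part has spectrum in $[-1/n,1]$. Raise its eigenvalues below $1/n$ to $1/n$ to obtain $S$.

(ii) Use the norm $|w|_*^2=\eta\sum_j(n/\eps_j)|w_j|^2$, which dominates $|y|^2$ by Cauchy--Schwarz. In the coordinates $\sqrt{n/\eps_j}\,w_j$, the law of $w+z$ given $w$ is a log-concave tilt of $\cN(w,I)$. By \eqref{eq:lsi} it is $1$-Lipschitz in $w$ for $W_2$. The second half of the Gibbs step contracts by $1-\eps_n$. Changing $X$ to $X'$ in \eqref{eq:gibbs} moves $w^+$ by at most $|X-X'|$ in the norm $|\cdot|_*$.

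Let $e_t$ be the $W_2$ distance to stationarity in this norm at time $t$. Since $\|R(y_t^\star)\|_2\le2\sqrt d+e_t$, we get
\[
e_{t+1}\le(1-\eps_n/2)e_t+2\eps_nd^{-3/2}.
\]
The tilted law has mode $0$, so $n\sum_j\E|w_j|^2\le2nd$ under it. Hence $e_1^2\le2nd\eta/\eps_n\le2^{n+1}d$. Both claims follow.
\end{proof}

\subsection{Accelerated Picard iteration}
We use the method of Taylor and Drori \cite[Section 2]{TD23}. There are bounded scalar sequences $(\alpha_i),(\alpha_i')$, depending only on $\kappa$, with the following property. Let $F$ be $1$-strongly convex with $\kappa$-Lipschitz gradient and minimizer $u_\star$. Starting from $x^0=z^0$, set
\begin{equation}\label{eq:item}
y^i=z^i+\alpha_i(x^i-z^i),\quad x^{i+1}=y^i-\tfrac1\kappa\nabla F(y^i),\quad z^{i+1}=z^i+\alpha_i'\big(y^i-z^i-\nabla F(y^i)\big).
\end{equation}
Then $|z^k-u_\star|\le\sqrt\kappa\,\rho^k|z^0-u_\star|$. We call $k$ such steps a \emph{block} of length $k$, with input $z^0$ and output $z^k$.

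For $y\in(\R^d)^N$ write $|y|_S=|S^{-1/2}y|$, so that $|y|\le|y|_S\le\sqrt n|y|$. Maps on $\R^d$ act on such $y$ at each time separately.

\begin{lemma}\label{lem:block}
Let $f:\R^d\to\R$ be convex with $L$-Lipschitz gradient, and let $y^\star\in(\R^d)^N$. Run a block of length $k$ with $\nabla F(y^i)$ replaced by
\[
y^i-y^\star+H\big(\nabla f(y^i)-\nabla f(y^\star)\big)+e^i .
\]
There is $C_0=C_0(\kappa)\ge1$ such that
\begin{align*}
|y^i-y^\star|_S&\le C_0^k\Big(|z^0-y^\star|_S+\sqrt n\sum_{j<i}|e^j|\Big)\qquad(i<k),\\
|z^k-y^\star|_S&\le\big(\sqrt\kappa\rho^k+C_0^kn^{-1/2}\big)|z^0-y^\star|_S+C_0^k\sqrt n\sum_{j<k}|e^j| .
\end{align*}
\end{lemma}
\begin{proof}
Change variables to $u=S^{-1/2}(y-y^\star)$ and put
\[
F(u)=\tfrac12|u|^2+\sum_tf\big((y^\star+S^{1/2}u)_t\big)-\ip{\nabla f(y^\star)}{S^{1/2}u}.
\]
This function is $1$-strongly convex, has $\kappa$-Lipschitz gradient, and is minimized at $0$. In the new variables the block is \eqref{eq:item} for $F$, with gradient error
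\[
S^{-1/2}\big[(H-S)(\nabla f(y^i)-\nabla f(y^\star))+e^i\big].
\]
Its norm is at most $6Ln^{-1/2}|y^i-y^\star|_S+\sqrt n|e^i|$. One step of \eqref{eq:item} is a $C$-Lipschitz function of the state and of the gradient error, and it fixes the origin. Induction gives the first bound. Comparison with the exact method gives the second, after enlarging $C_0$.
\end{proof}

\subsection{Upper bound for $c>\zs$}
\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Choose constants $\rho_1\in(\rho,1)$, $k$ and $n$, in this order, so that
\[
2c\log(1/\rho_1)>1,\qquad 3\sqrt\kappa\rho^k\le\rho_1^k,\qquad C_0^kn^{-1/2}\le\rho^k .
\]
Take $\eta$ and $\Phi$ from Proposition~\ref{prop:local} with $\ell=\sqrt\Lambda\log\Lambda$, and choose $h$ to give this $\eta$. Then $N=e^{O(\ell)}$, the depth of $\Phi$ is $o(\sqrt\Lambda)$, and Lemma~\ref{lem:chain}(ii) applies.

\emph{The algorithm.} Draw $\Xi$ and $\omega_1,\dots,\omega_N$ once, and start from the zero trajectory. An \emph{epoch} names the current trajectory $\bar y$ and computes all $\bar X_t=\Phi(\bar y_t,\omega_t)$ in parallel. It then runs $B=\lceil\sqrt\Lambda\rceil$ successive blocks of length $k$, with $\nabla F(y)$ replaced by $y-\Xi+H\hat g(y)$, where
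\[
\hat g_t(y)=g_t(\bar y)+\nabla U(\bar X_t+y_t-\bar y_t)-\nabla U(\bar X_t).
\]
An epoch takes $(1+o(1))kB$ rounds of width $e^{O(\ell)}$.

\emph{The gradient error.} By \eqref{eq:fixed}, Lemma~\ref{lem:block} applies with $f=U_\eta$ and error $e=H\xi$ at the point $y$, where
\[
\xi_t=\hat g_t(y)-g_t(y^\star)-m_\eta(y_t)+m_\eta(y^\star_t).
\]
Put $\Delta_t=|\bar y_t-y^\star_t|+|y_t-y^\star_t|$. Proposition~\ref{prop:local}(ii) gives $|\xi_t|\le C\eta^{-1/4}\Delta_t$.

Since $H$ is strictly lower triangular, the $t$th entries of $y^\star$ and of all iterates depend only on the randomness before time $t$. Let $\E_t$ denote expectation given that randomness. By \eqref{eq:mean}, \eqref{eq:stab} and Proposition~\ref{prop:local}(i), the conditional means of
\[
g_t(\bar y),\qquad \nabla U(\bar X_t+y_t-\bar y_t),\qquad \nabla U(\bar X_t),\qquad g_t(y^\star)
\]
are $m_\eta(\bar y_t)$, $m_\eta(y_t)$, $m_\eta(\bar y_t)$, $m_\eta(y^\star_t)$, each up to an error $C\eta\Delta_t+Cd^{-10}\eta^{-1}R(y^\star_t)$. So $|\E_t\xi_t|$ obeys a bound of the same form. The vectors $\xi_t-\E_t\xi_t$ are orthogonal in $L^2$. By Lemma~\ref{lem:chain}(i), their image under $H$ has $L^2$ norm at most $\sqrt\eta\,\|\xi\|_2$. Therefore
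\begin{equation}\label{eq:graderr}
\|e\|_2\le C\eta^{1/4}\big(\|\bar y-y^\star\|_2+\|y-y^\star\|_2\big)+d^{-9}.
\end{equation}

\emph{Convergence.} Let $E_j$ be the root mean square of $|\cdot-y^\star|_S$ after $j$ blocks of an epoch. By \eqref{eq:graderr}, induction and the first bound of Lemma~\ref{lem:block}, every point $y^i$ of the next block has error at most $C(E_j+\eta^{1/4}E_0+d^{-9})$. The second bound then gives
\[
E_{j+1}\le\rho_1^kE_j+C\eta^{1/4}E_0+Cd^{-9}.
\]
Since $\eta^{1/4}=o(\rho_1^{kB})$, we obtain $E_B\le2\rho_1^{kB}E_0+Cd^{-9}$.

Reserve enough rounds for two more calls of $\Phi$, and fill the rest with $(1-o(1))c\Lambda/(kB)$ epochs. The initial error is at most $C\sqrt{Nd}=d^{1/2+o(1)}$. The final trajectory $\hat y$ thus satisfies
\[
\|\hat y-y^\star\|_2\le d^{1/2+o(1)}\rho_1^{c\Lambda}+Cd^{-9}\le d^{-\beta}
\]
for a constant $\beta\in(0,1)$. Hence $W_2(\hat y_N,\mu_\eta)\le2d^{-\beta}$.

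With a fresh seed let $X=\Phi(\hat y_N,\omega)$. Then $W_2(X,\pi)\le3d^{-\beta}$ by \eqref{eq:stab}. Put $Y=(1-\eta)X+\sqrt{\eta(1-\eta)}\,G$. By \eqref{eq:smooth}, $\TV(Y,\mu_\eta)\le Cd^{-\beta}\eta^{-1/2}=o(1)$. Finish with \eqref{eq:finish}.
\end{proof}

\subsection{Upper bound for $c<\zs$}
In this subsection $\beta=1-c/\zs\in(0,1)$.

\begin{lemma}[Wasserstein sampling]\label{lem:wass}
For each fixed integer $T_0\ge0$ there is a sampler with depth $T-T_0$ and width $\exp(O(d^{\beta/2}))$ whose output $X$ satisfies $W_2(X,\pi)\le C\rho^{-T_0}d^{\beta/2}$.
\end{lemma}
\begin{proof}
Take $n=\lceil d^{\beta/2}\rceil$, $h=4^{-n}d^{-5}$ and $\Phi(y,G)=y-\eta\nabla U(y)+\sqrt\eta\,G$. Then $N=e^{O(n)}$, and Lemma~\ref{lem:chain}(ii) applies by \eqref{eq:euler}. Equation \eqref{eq:fixed} becomes $y^\star+H\nabla U(y^\star)=b$, where $b$ is the trajectory for $U=0$. That trajectory is an exact Gaussian chain started at $0$, so $\|b\|_2^2\le Nd$.

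Write $p=\nabla U(y^\star)$. Cocoercivity and Lemma~\ref{lem:chain}(i) give
\[
|p|^2/L\le\ip{p}{y^\star}=\ip pb-\ip p{Hp}\le|p||b|+6|p|^2/n .
\]
So $|p|\le2L|b|$, and $|b-y^\star|_S=|S^{-1/2}Hp|\le C|b|$.

Start from $b$ and run $T-T_0$ steps with $\nabla F(y)$ replaced by $y-b+H\nabla U(y)$. Split them into $O(1)$ blocks whose lengths $k$ satisfy $(C_0/\rho)^k\le\sqrt n$. This is possible because $\log n\ge\beta\Lambda/2$. By Lemma~\ref{lem:block} with $e^i=0$, each block contracts the error by $2\sqrt\kappa\rho^k$. So the result satisfies $\|\hat y-y^\star\|_2\le C\rho^{T-T_0}\sqrt{Nd}$. Return $\hat y_t$ for a uniformly random $t>N/2$. The claim follows from Lemma~\ref{lem:chain}(ii) and $W_2(\mu_\eta,\pi)\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Now let $\eta=d^{-\beta/2}$. The procedure $\Phi$ of Proposition~\ref{prop:local} makes $d^{O(1)}$ queries in $O(1)$ rounds.

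\emph{Step 1: evaluating the smoothed potential.} Let $\hat m(y)$ be the average of $d^{20}$ independent copies of $\nabla U(\Phi(y,\omega))$. By \eqref{eq:mean}, $\|\hat m(y)-m_\eta(y)\|_2\le Cd^{-10}R(y)$. Insert this estimate in a Riemann sum with $d^{10}$ nodes for
\[
U_\eta(y)-U_\eta(0)=\int_0^1\ip{m_\eta(sy)}{y}\,ds .
\]
For $|y|\le d$ the $L^2$ error is at most $Cd^{-8}$. The median of $d^2$ repetitions has error at most $1/d$, except with probability $e^{-d^2}$. Both estimates take $O(1)$ rounds and $d^{O(1)}$ queries. We choose $T_0$ to cover three successive calls of this kind.

\emph{Step 2: learning a proposal.} Take $X$ from Lemma~\ref{lem:wass} and put $Y=(1-\eta)X+\sqrt{\eta(1-\eta)}\,G$. Then $W_2(Y,\mu_\eta)\le Cd^{\beta/2}$. Let $\mathcal F$ be the net of Lemma~\ref{lem:net}, which is fixed in advance. In parallel, draw $\lceil d^3\log(2|\mathcal F|)\rceil$ independent copies of $(Y,\hat m(Y))$. This uses width $\exp(\Lambda^Cd^{\beta/2})\le\exp(d^\beta)$. Choose $\hat U\in\mathcal F$ to minimize, over $U'\in\mathcal F$, the empirical mean of
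\[
\min\{d,\ |\nabla U'_\eta(Y)-\hat m(Y)|\}.
\]

By Hoeffding's inequality, with probability $1-o(1)$ all these empirical means are within $1$ of their expectations. We condition on this event. The function $\psi_{U'}=|\nabla U'_\eta-\nabla U_\eta|$ is $2L$-Lipschitz, so each expectation is within $Cd^{\beta/2}$ of $\E_{\mu_\eta}\min\{d,\psi_{U'}\}$. The latter is at most $1$ for some member of the net. Hence $\E_{\mu_\eta}\min\{d,\psi_{\hat U}\}\le Cd^{\beta/2}$, and the median of $\psi_{\hat U}$ under $\mu_\eta$ is at most $Cd^{\beta/2}$. Its variance is at most $4L^2$ by the Poincar\'e inequality. Thus
\begin{equation}\label{eq:fisher}
\E_{\mu_\eta}|\nabla\hat U_\eta-\nabla U_\eta|^2\le Cd^\beta .
\end{equation}

\emph{Step 3: resampling.} Let $\hat\mu_\eta$ be the law defined as $\mu_\eta$ with $\hat U$ in place of $U$. We can sample it without queries. Put $w=d\mu_\eta/d\hat\mu_\eta\propto e^{\hat U_\eta-U_\eta}$. By \eqref{eq:fisher}, \eqref{eq:lsi} and the Poincar\'e inequality, $\log w$ has mean and variance at most $Cd^\beta$ under $\mu_\eta$. So $\mu_\eta(w>M)=o(1)$ for $M=\lceil\exp(C'd^\beta)\rceil$ with $C'$ large.

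Draw $Y_1,\dots,Y_{M^2}$ independently from $\hat\mu_\eta$, and select one with probability proportional to $w(Y_i)$. We use the usual truncation argument, as in \cite{CD18}. For a Borel set $E$, split $w$ according to whether $w\le M$. This gives
\[
\E\Big|M^{-2}\sum_iw(Y_i)\mathbf 1_E(Y_i)-\mu_\eta(E)\Big|\le M^{-1/2}+2\mu_\eta(w>M)=o(1),
\]
uniformly in $E$. Applying it to $E$ and to $\R^d$ shows that the selected point is within $o(1)$ of $\mu_\eta$ in TV.

Since $M=e^{O(d)}$, with probability $1-o(1)$ all $|Y_i|\le d$ and Step 1 gives all the weights, up to a common constant, within a factor $e^{\pm1/d}$. Using these estimates therefore changes the law of the selected point by $o(1)$. Finish with \eqref{eq:finish}. The width is $\exp(O(d^\beta))$.
\end{proof}

\appendix

\section{Proofs for the lower bound}\label{app:lower}

\begin{proof}[Proof of Lemma~\ref{lem:hard}]
We use the notation of Section~\ref{sec:hard}. Constants $C$ in this proof do not depend on $\eps$. We have $a_1\le\eps\sqrt d$, $a_{r+1}=0$ and
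\begin{equation}\label{eq:arec}
a_{j+1}=\rho a_j-(1-\rho)\Delta .
\end{equation}
Hence $\sum_{j\ge i}a_j\le ta_i$. For $j\ge1$ it follows that $|\nabla\ell_j|\le\kappa\eps\sqrt d$ and $0\le b_j\le C\eps^2d$. We will use the following observation twice:
\begin{equation}\label{eq:touch}
\text{if $h'\ge h$, with equality at the proximal point of $h$ at $z$, then $\widetilde h'(z)=\widetilde h(z)$.}
\end{equation}

(i) The envelope of a convex function is convex with $L$-Lipschitz gradient, and convolution preserves this. The function $h_i\ge0$ vanishes on the ball of radius $2$. So does $\widetilde h_i$, and hence $U^{(i)}$ vanishes near the origin.

(ii) Let $(x',y')$ be within distance $2$ of an $i$-unaligned point $(x,y)$. Let $p$ be the second component of the proximal point of $h_i$ at $(x',y')$. By \eqref{eq:touch}, it suffices to show that $\ell_j(p)\le\max\{\ell_0(p),\ell_i(p)\}$ for $j>i$. If $|p|\ge4\sqrt d$, then $\ell_0(p)\ge\sqrt d|p|/4\ge\ell_j(p)$.

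Suppose $|p|<4\sqrt d$. Wherever $\ell_0$ is active, its gradient is a positive multiple of the position. The optimality condition therefore gives
\[
p=\theta(y'-g/L),\qquad 0<\theta\le1,\qquad g\in\operatorname{conv}\{0,\nabla\ell_1,\dots,\nabla\ell_i\}.
\]
It follows that $\theta|y|\le6\sqrt d$, and so $\theta|y'_j|\le\tau/2+2\le\tau$ for $j\ge i$. Thus $p_i\le ta_i/L+\tau$, and $|p_j|\le\tau$ for $j>i$. For $j>i$ we conclude that
\begin{align*}
\ell_i(p)-\ell_j(p)&=b_i-b_j-(t-1)a_ip_i+\sum_{i<k<j}a_kp_k+ta_jp_j\\
&\ge b_i-b_{i+1}-\frac{t(t-1)}La_i^2-t\tau\sum_{k\ge i}a_k\ \ge\ 0 .
\end{align*}

(iii) Put $a=\sum_ja_ju_j$ and $h_\circ(x,y)=\frac12|x|^2-\delta d-\ip ay$, so that $h_\circ\le h_{r+1}$. The proximal point of $h_\circ$ at $(x,y)$ is $(Lx/\kappa,\ y+a/L)$. Up to a constant, $\widetilde h_\circ*\varphi=\frac L{2\kappa}|x|^2-\ip ay$. The corresponding target is $\pi_\circ=\cN(0,(1+L/\kappa)^{-1}I)\otimes\cN(a,I)$. The event
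\[
E=\{|x|\ge0.4\sqrt d,\quad |y|\le\sqrt d,\quad |y_j-a_j|\le\tau/2\text{ for all }j\le r\}
\]
satisfies $\pi_\circ(E)\ge1-Cre^{-\tau^2/C}$. It contains no $r$-unaligned point, because $a_r\ge\tau$.

Let $(x',y')$ be within distance $1$ of $E$, and put $p=y'+a/L$. Then $\frac12|Lx'/\kappa|^2\ge2\delta d$ and $\ell_0(p)\le-d\le-\delta d\le\ell_{r+1}(p)$. Also $|p_j-\kappa a_j/L|\le\tau$. Write $s_i=\sum_{j\ge i}a_j^2$, and note that $\kappa+t(t-1)=\kappa t(1-\rho^2)$. For $1\le i\le r$,
\[
\ell_{r+1}(p)-\ell_i(p)=ta_ip_i-\sum_{j\ge i}a_jp_j-b_i\ge\frac{\kappa t}L\big(a_i^2-(1-\rho^2)s_i\big)-C\tau a_i .
\]
By \eqref{eq:arec},
\[
a_i^2-(1-\rho^2)s_i\ge\rho^2a_i^2-a_{i+1}^2\ge\rho(1-\rho)\Delta a_i .
\]
Since $\tau=\eps\Delta$, we get $\ell_{r+1}(p)\ge\ell_i(p)$ for small $\eps$.

By \eqref{eq:touch}, $U^{(r+1)}=\widetilde h_\circ*\varphi$ on $E$, while $U^{(r+1)}\ge\widetilde h_\circ*\varphi$ everywhere. So the normalizing constant of $\pi$ is at most that of $\pi_\circ$, and $\pi(E)\ge\pi_\circ(E)$.
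\end{proof}

\section{Proofs for the upper bounds}\label{app:upper}

Throughout this appendix $K=\lceil20\Lambda\rceil$.

\subsection{A family of transports}
Fix $x\in\R^d$ and $0<\sigma\le1$. Let $\gamma$ be the standard Gaussian law of $z=(z_1,z_2)\in\R^d\times\R^d$. For $a\in\R^2$ with $v=1-|a|^2>0$, write $a\cdot z=a_1z_1+a_2z_2$ and
\[
M_k(a,z)=\sigma^k(\nabla^kU_{\sigma^2v})(x+\sigma a\cdot z),\qquad \nu_a\propto e^{-M_0(a,\cdot)}\gamma .
\]
Let $\nabla_i$ be the gradient in $z_i$. Its adjoint in $L^2(\nu_a)$ is $\delta_iu=\ip{z_i+a_iM_1}{u}-\operatorname{div}_iu$.

The heat equation gives $\partial_vU_v=\frac12(\Delta U_v-|\nabla U_v|^2)$, and hence $\partial_{a_i}M_0=\delta_iM_1$. Equivalently, $\partial_{a_i}(e^{-M_0}\gamma)=\operatorname{div}_i(M_1e^{-M_0}\gamma)$. This is a continuity equation. So along any piecewise smooth path $a(t)$ in the open unit disc, the flow
\begin{equation}\label{eq:flow}
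\dot z_i=-\dot a_i\,M_1(a,z)\qquad(i=1,2)
\end{equation}
carries $\nu_{a(0)}$ to $\nu_{a(t)}$. In particular, the flow around a loop based at $a=0$ preserves $\gamma$. Differentiation along the flow in direction $a_i$ is the operator $D_i=\partial_{a_i}-\ip{M_1}{\nabla_i}$.

\subsection{Derivative bounds}
For a tensor $E$ with at least two indices, let $\|E\|_\diamond$ be the largest operator norm obtained by splitting the indices into two nonempty groups. Then $|E|\le\sqrt d\,\|E\|_\diamond$. The next bound and its proof are essentially those of \cite{Ope26}.

\begin{lemma}\label{lem:cum}
For $k\ge2$, we have $\|M_k\|_\diamond\le L\sigma^2(k!)^3v^{1-k/2}$ pointwise.
\end{lemma}
\begin{proof}
Differentiating \eqref{eq:mean} gives $\nabla^kU_s(y)=s^{1-k}\operatorname{cum}(\nabla U(X),X,\dots,X)$ for $X\sim\pi_{y,s}$. It therefore suffices to show that $1$-Lipschitz maps $F_1,\dots,F_k$ of $X$ satisfy $\|\operatorname{cum}(F_1,\dots,F_k)\|_\diamond\le(k!)^3s^{k/2}$.

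For $A\subset[k]$, let $\mathcal P_A$ be the coefficient that is multilinear in $(t_i)_{i\in A}$ in the expansion of $e^{\sum\ip{t_i}{F_i}}/\E e^{\sum\ip{t_i}{F_i}}$. For $A\ne\emptyset$ it has mean zero, and $\nabla\mathcal P_A=\sum_{i\in A}\nabla F_i\otimes\mathcal P_{A\setminus i}$. The Poincar\'e inequality and induction give $\|\ip E{\mathcal P_A}\|_2\le|A|!\,s^{|A|/2}|E|$ for every constant tensor $E$. So for disjoint nonempty $A,B$, the matrix $\E[\mathcal P_A\otimes\mathcal P_B]$ has operator norm at most $|A|!\,|B|!\,s^{(|A|+|B|)/2}$.

Fix a split $[k]=A\sqcup B$. Taking the logarithm of the generating function of these matrices gives
\[
\operatorname{cum}(F_1,\dots,F_k)=\sum_\Pi(-1)^{|\Pi|-1}(|\Pi|-1)!\bigotimes_{S\in\Pi}\E[\mathcal P_{S\cap A}\otimes\mathcal P_{S\cap B}],
\]
where $\Pi$ runs over the partitions whose blocks all meet both $A$ and $B$. There are at most $k!$ terms, each of norm at most $(k!)^2s^{k/2}$.
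\end{proof}

\begin{lemma}[Derivatives along the flow]\label{lem:time}
For $k\ge1$, we have $\|D_i^kM_1\|_{L^2(\nu_a)}\le\sigma^2\sqrt d\,(Ck)^{Ck}v^{-k}$.
\end{lemma}
\begin{proof}
Fix $i$, drop it from the notation, and write $\alpha=a_i$. Define \emph{terms} recursively.
\begin{itemize}
\item Each $M_j$ with $j\ge2$ is a term.
\item If $E$ is a term with at least two free indices, so is $\delta E$, with $\delta$ acting on one of them.
\item If $E,E'$ are terms, so is any contraction $E*E'$ along one or more pairs of indices in which both factors keep a free index.
\end{itemize}
Such contractions satisfy $\|E*E'\|_\diamond\le\|E\|_\diamond\|E'\|_\diamond$. Indeed, in any split the two groups can be named so that $E$ has a free index in the first and $E'$ has one in the second. The matrix of $E*E'$ is then a product $(I\otimes E')(E\otimes I)$.

The heat equation and the definition of $\delta$ give
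\begin{align*}
DM_j&=\delta M_{j+1}+\alpha\sum_{\emptyset\ne S\subsetneq[j]}M_{|S|+1}*M_{j-|S|+1},& D\delta E&=\delta DE+\alpha\,\delta(M_2*E),\\
\nabla M_j&=\alpha M_{j+1},&\nabla\delta E&=\delta\nabla E+E+\alpha^2M_2*E,
\end{align*}
with one contracted pair in each product. We also have
\begin{equation}\label{eq:pull}
(\delta E)*E'=\delta(E*E')+E*\nabla E',
\end{equation}
where in the last product the new index is contracted with the index on which $\delta$ acted. By the product rule, $D$ and $\nabla$ send terms to linear combinations of terms.

Suppose a term has factors $M_{j_1},\dots,M_{j_p}$ and contains $q$ symbols $\delta$. Define its \emph{size} as $q+\sum j_l$, its \emph{degree} as $q+\sum(j_l-2)$, and its \emph{weight} as $\prod(j_l!)^3$. The weight of a linear combination is the sum of the weights times the absolute coefficients, with $\alpha$ replaced by $1$.

The operator $D$ raises size and degree by at most $2$, and $\nabla$ raises them by at most $1$. On terms of size $s$, each multiplies the weight by at most $Cs^C$. For the sum over $S$ this follows from $\binom jl((l+1)!\,(j-l+1)!)^3\le j^6(j!)^3$ for $1\le l<j$. Differentiating the coefficients, which are monomials in $\alpha$ of degree at most $k$, costs a factor $k$. Since $DM_1=\delta M_2$, the field $D^kM_1$ is a combination of terms with size at most $2k+1$, degree at most $2k$, at most $k$ symbols $\delta$, and total weight at most $(Ck)^{Ck}$.

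Now remove the symbols $\delta$ one at a time. Move an outermost $\delta$ to the front by \eqref{eq:pull}; all the extra terms have fewer symbols $\delta$. Integration by parts and the formula for $\nabla\delta$ give $\|\delta E\|_2\le\|\nabla E\|_2+C\|E\|_2$. So the $L^2$ norm of a term is at most a sum of norms of terms with fewer symbols $\delta$, no larger size or degree, and total weight larger by a factor at most $Ck^C$. All fields have polynomial growth, which justifies the integrations by parts.

After at most $k$ such steps no $\delta$ remains. By Lemma~\ref{lem:cum} and submultiplicativity, each remaining term has norm at most $\sqrt d\,C^k\sigma^2v^{-k}$ times its weight.
\end{proof}

We next bound spatial derivatives. For a smooth map $F$ put
\[
[F]_k=\sup_{z,\ |u|=1}|\nabla^k\ip uF(z)|,\qquad \maj F_r=\sum_{k=1}^{4K}\frac{r^k}{k!}[F]_k .
\]
Fa\`a di Bruno's formula gives
\begin{equation}\label{eq:faa}
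|\nabla^k(f\circ F)|\le\sum_{\Pi}|(\nabla^{|\Pi|}f)\circ F|\prod_{S\in\Pi}[F]_{|S|},
\end{equation}
where $\Pi$ runs over the partitions of $[k]$. Hence $\maj{F'\circ F}_r\le\maj{F'}_{\maj F_r}$.

Consider a path of length at most $4$ on which $v\ge b^2$. Lemma~\ref{lem:cum} gives $\maj{M_1}_r\le16L\sigma^2r$ whenever $r\le b/(4K+1)^3$. Apply Gr\"onwall's inequality to \eqref{eq:flow}. The flow map $Z$ along the path then satisfies, with $M_1$ taken at the endpoint,
\begin{equation}\label{eq:space}
\maj{Z-\mathrm{id}}_r+\maj{M_1\circ Z}_r\le C\sigma^2r\qquad\text{for } r=e^{-64L}b/(4K+1)^3 .
\end{equation}

\subsection{Proof of Lemma~\ref{lem:net}: a net for smoothed scores}
Take $x=0$, $\sigma=1$, $b=\sqrt\eta$ and the segment from $0$ to $(\sqrt{1-\eta},0)$. For $G\sim\gamma$, the vector $Y_U=\sqrt{1-\eta}\,Z(G)_1$ has law $\mu_\eta$. Put $\Psi_U=(Y_U,\nabla U_\eta(Y_U))\in L^2(\gamma)$. Then $\|\Psi_U\|_2\le C\sqrt d$, and \eqref{eq:space} gives $\|\nabla^K\Psi_U\|_2\le C\sqrt d\,(K/r)^K$.

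Let $k=K+\lceil(eK/r)^2\rceil\le\Lambda^C/\eta$. The part of $\Psi_U$ of Hermite degree above $k$ has norm at most $(k-K)^{-K/2}\|\nabla^K\Psi_U\|_2\le C\sqrt d\,e^{-K}$. So all the $\Psi_U$ lie within $o(1)$ of a ball of radius $C\sqrt d$ in a fixed space of dimension at most $(2d+1)^{k+1}$.

Choose $\mathcal F$ so that its images form a maximal $1/\kappa$-separated subset of $\{\Psi_U:U\in\cU\}$. A volume comparison gives $\log|\mathcal F|\le\exp(\Lambda^C/\eta)$. If $\|\Psi_U-\Psi_{U'}\|_2\le1/\kappa$, then
\[
\|\nabla U_\eta(Y_U)-\nabla U'_\eta(Y_U)\|_2\le\|\nabla U_\eta(Y_U)-\nabla U'_\eta(Y_{U'})\|_2+L\|Y_U-Y_{U'}\|_2\le1 .
\]
This proves the lemma. \qed

\subsection{Noisy means from repeated loops}
We will go around one loop many times. The next lemma allows us to interpolate in the number of turns.

\begin{lemma}\label{lem:loop}
Let $\Theta$ be the flow map of a loop based at $0$, of length at most $4$, on which $v\ge b^2$. Let $\cK f=f\circ\Theta$. Let $g=\sigma^{-1}M_1\circ Z$, where $Z$ is the flow map of an initial part of the loop. If $\sigma\le1/\Lambda$, then
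\[
\|(\cK-1)^Kg\|_{L^2(\gamma)}\le\sqrt d\,(\Lambda^C\sigma^2b^{-4})^K .
\]
\end{lemma}
\begin{proof}
The operator $\cK$ is unitary on $L^2(\gamma)$. By \eqref{eq:space}, $\maj{\Theta-\mathrm{id}}_r\le\eps r$ with $\eps=C\sigma^2$. In particular $\|\nabla\Theta-I\|\le\eps$. Let $\Pi_n$ be the projection on Hermite degree $n$. Suppose $f=\Pi_nf$ and $\|f\|_2=1$, where $n\ge1$ and $f$ may be tensor-valued.

For a polynomial $\phi$, put $\psi=\phi\circ\Theta^{-1}$. Then $\ip{\nabla f}{\nabla\psi}=n\ip f\psi=n\ip{\cK f}\phi$ in $L^2(\gamma)$. By the chain rule, this differs from $\ip{\nabla\cK f}{\nabla\phi}$ by at most $6\eps\sqrt n\|\nabla\phi\|_2$. Duality gives
\[
\sum_{m\ge1}\frac{(m-n)^2}m\|\Pi_m\cK f\|_2^2\le36\eps^2n .
\]
Since $\Pi_0\cK f=0$, it follows that $\|(1-\Pi_n)\cK f\|_2\le9\eps n$.

For the diagonal part, use $\nabla\Pi_n=\Pi_{n-1}\nabla$ and $\|\nabla\cK f-\cK\nabla f\|_2\le\eps\sqrt n$. These give
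\[
\|\Pi_n(\cK-1)\Pi_n\|\le\eps+\|\Pi_{n-1}(\cK-1)\Pi_{n-1}\|\le\dots\le\eps n .
\]
Summing over degrees and using Cauchy--Schwarz, we obtain for general $f$
\begin{equation}\label{eq:koop}
\|(\cK-1)f\|_2\le10\eps\sum_nn\|\Pi_nf\|_2\le C\eps\sum_{j=1}^4\|\nabla^jf\|_2 .
\end{equation}

Put $|f|_k=\sum_{j=1}^kr^j\|\nabla^jf\|_2/j!$ for $k\ge1$, and $|f|_0=\|f\|_2$. Write
\[
\nabla^j(\cK-1)f=(\nabla^j\cK f-\cK\nabla^jf)+(\cK-1)\nabla^jf .
\]
Expand $\Theta=\mathrm{id}+(\Theta-\mathrm{id})$ in Fa\`a di Bruno's formula and estimate as in \eqref{eq:faa}. The first summands then contribute at most $((1+\eps)^k-1)|f|_k$ to $|(\cK-1)f|_k$. Bounding the second summands by \eqref{eq:koop} gives
\[
|(\cK-1)f|_k\le C\eps(K/r)^4|f|_{k+4}\qquad(0\le k\le4K-4).
\]
Iterate this $K$ times, and use $|g|_{4K}\le\sqrt d\,\maj g_r\le\sqrt d$.
\end{proof}

The next lemma expresses $m_{\sigma^2}(x)$ plus Gaussian noise through a few other means. Each of them has either a much smaller variance parameter or a very small coefficient.

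\begin{lemma}\label{lem:mean}
There is an integer $P$ with $\Lambda\le P\le\Lambda^C$ for which the following holds. Let
\[
d^{-2}\le b\le1/P,\qquad 0<\theta\le b^3,\qquad n\in\mathbb N,\qquad n\sigma^2\le b^5,
\]
and put $q=\sqrt{1-2b^2}$, $s_0=1/(n\sigma\theta)$. There are at most $P$ points $a^k\in\R^2$ and scalars $B_{kl},c_k$, independent of $U$ and $x$, with these properties. Write $v_k=1-|a^k|^2$ and $\alpha_k=a^k_1/q$.
\begin{enumerate}
\item[(a)] We have $v_k\ge b^2$, $0\le1-\alpha_k\le\min\{1,2\sqrt{v_k}\}$ and $|B_{kl}|\le4n\sigma^2$.
\item[(b)] Each $k$ is of type 1, with $|c_k|\le1$ and $v_k\le2b^2$, or of type 2, with $|c_k|\le P\theta$.
\item[(c)] For $G=(G_1,G_2)\sim\gamma$, the solution of
\[
y_k=x+\sigma a^k\cdot G+\sum_lB_{kl}g_l,\qquad g_k=m_{\sigma^2v_k}(y_k),
\]
satisfies $W_2\big(\sum_kc_kg_k-s_0G_2,\ \cN(m_{\sigma^2}(x),s_0^2I)\big)\le d^{-18}$.
\end{enumerate}
\end{lemma}
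\begin{proof}
By Lemma~\ref{lem:time} and Taylor's theorem, there is $h_0=\Lambda^{-C}$ with the following property. On any axis-parallel segment of length at most $2h_0\min v$, the function $\sigma^{-1}M_1$ along the flow is uniformly within $\sqrt d\,e^{-K}$ in $L^2$ of a polynomial in time of degree less than $K$. We take $P$ to be a sufficiently large power of $\Lambda$, rounded up.

\emph{The identity.} Start \eqref{eq:flow} at $z=G$ and go $n$ times, at unit speed, around the polygon
\[
(0,0)\to(q,0)\to(q,\theta)\to(0,\theta)\to(0,h_0)\to(0,0).
\]
On this polygon $v\ge\max\{b^2,q^2-a_1^2\}$ or $v\ge1/2$. This gives the first two claims of (a) for all its points. At position $t$ of turn $i\in\{0,\dots,n-1\}$, put $y(i,t)=x+\sigma a\cdot z$ and $g(i,t)=m_{\sigma^2v}(y(i,t))$. By \eqref{eq:flow},
\begin{equation}\label{eq:volterra}
y(i,t)=x+\sigma a(t)\cdot G-\sigma^2\int\ip{a(t)}{\dot a(t')}\,g(i',t'),
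\end{equation}
where the integral runs over the part of the path before $(i,t)$.

Let $g^+(i,u)$ be the value of $g$ at $(q,u)$ on the second side. Let $g^-(i,u)$ be its value at $(0,u)$ on the last side, so that $g^-(i,0)=m_{\sigma^2}(x)$. The excursion above height $\theta$ retraces itself and does not move $z$. So the final value $z_2^{\rm end}$ satisfies
\begin{equation}\label{eq:identity}
m_{\sigma^2}(x)-s_0z_2^{\rm end}=-s_0G_2+\frac1{n\theta}\sum_i\int_0^\theta\big[g^+(i,u)-g^-(i,u)+g^-(i,0)\big]du .
\end{equation}
The loop preserves $\gamma$, so the left side has law $\cN(m_{\sigma^2}(x),s_0^2I)$.

\emph{Interpolation.} Cut the polygon into $O(\Lambda/h_0)$ segments as in the first paragraph. On the horizontal sides their lengths decrease geometrically towards $a_1=q$. The second and last sides are single segments.

In the variable $i$ we have $g(i,t)=\cK^ig(0,t)$. By Lemma~\ref{lem:loop} and Newton's forward difference formula, this is within $\sqrt d\,(n\Lambda^C\sigma^2b^{-4})^K\le\sqrt d\,e^{-K}$ of a polynomial in $i$ of degree less than $K$.

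On each segment, and in $\{0,\dots,n-1\}$, choose $K$ nodes that maximize the absolute Vandermonde determinant. If $n\le K$, use all values of $i$. By maximality, every Lagrange basis function is bounded by $1$ on its domain. The product interpolant $\tilde g$ therefore satisfies
\[
\|g(i,t)-\tilde g(i,t)\|_2\le(K+1)^2\sqrt d\,e^{-K}\le d^{-19}
\]
everywhere. Index its nodes by $k$, and let $a^k$ be their positions.

Replace $g$ by $\tilde g$ in \eqref{eq:volterra} at the nodes. This defines $B_{kl}$, with $|B_{kl}|\le4n\sigma^2$. The same replacement in \eqref{eq:identity} defines $c_k$. Nodes on the second side are of type 1. On the last side, Markov's polynomial inequality bounds the derivatives of the basis functions by $2K^2/h_0$, so $|c_k|\le K^2\theta/h_0$. All other $c_k$ vanish.

The true nodal values solve the equations in (c) up to residuals of $L^2$ norm at most $d^{-19}$. These equations are a contraction in the maximum norm, with constant $4n\sigma^2PL\le1/2$. So the total error in \eqref{eq:identity} is at most $CP^2d^{-19}\le d^{-18}$.
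\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}: the parallel local sampler}

\paragraph{Parameters.}
For a large constant $C_1$ put
\begin{gather*}
I_0=\Big\lceil\frac{\log(400\Lambda^2)}{\log1.05}\Big\rceil,\qquad J=\lceil40\Lambda/\ell\rceil,\qquad N=(J+1)I_0P,\\
P_1=e^{C_1\log^2\Lambda},\qquad \lambda_j=e^{-\ell}P_1^{-j}\quad(0\le j\le J).
\end{gather*}
Since $\ell\ge\sqrt\Lambda\log\Lambda$, we have $P_1=e^{o(\ell)}$ and $P_1^J\le e^{41C_1\ell}$. Take $A=41C_1+2$. Then $\lambda_J\ge5\eta\ge1/d$.

\paragraph{Systems.}
A \emph{system} is a finite family of equations
\[
y_p=\xi_p+\sum_{p'}A_{pp'}g_{p'},\qquad g_p=m_{\sigma_p^2}(y_p),
\]
with known vectors $\xi_p$ and known scalars $A_{pp'}$ and $\sigma_p\in(0,\sqrt\eta]$. It has \emph{parameter} $\lambda$ if
\[
|A_{pp'}|\le\lambda\min\{1,\sigma_p/\sigma_{p'}\}\qquad\text{for all }p,p' .
\]
It has \emph{level} $j$ if it has parameter $\lambda_j$ and at most $(J-j+1)I_0P$ indices. Such a system is a contraction in the maximum norm. So its solution is unique and $2$-Lipschitz in $\xi$. Also $|y_p|+|g_p|\le CR$, where $R=\sqrt d+\max_p|\xi_p|$.

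We define two routines. For a system of level $j$ and $\sigma_p/2\le\tau\le\sigma_p$, the routine $\Cen_j(p,\tau)$ approximates $\cN(y_p,\tau^2I)$. The routine $\Mean_j(p,s)$ approximates $\cN(g_p,s^2I)$. Every call uses fresh randomness. To \emph{top up} means to add an independent centered Gaussian that brings the intended variance to the required value.

\paragraph{The routine $\Cen_j(p,\tau)$.}
If $j=0$, return $\xi_p+\tau G$. Otherwise return
\[
\xi_p+\sum_{p'}A_{pp'}\,\Mean_j\Big(p',\frac{\sigma_{p'}}{2N\lambda_j}\Big),
\]
topped up. This is possible because the intended variance of the sum is at most $\sigma_p^2/(4N)$.

\paragraph{The routine $\Mean_j(p,s)$.}
Write $\sigma=\sigma_p$, $\lambda_*=2^{-I_0}\lambda_{j-1}$ and
\[
u=\log(\lambda_*s/\sigma),\qquad u'=\min\{u,\ \log(\lambda_*/\sigma^2)\}.
\]
If $u\ge20\Lambda$, compute $w=\Cen_{j-1}(p,\sigma)$ and return $\nabla U(w)+sG$. These are the only oracle queries.

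Otherwise apply Lemma~\ref{lem:mean} with
\[
b=e^{-u'/10},\qquad \theta=e^{-u/2},\qquad n=\lceil2/(\sigma s\theta)\rceil .
\]
Compute $w=\Cen_{j-1}(p,q\sigma)$ and draw $G_2$. Extend the system, for the duration of this call, by indices $k$ with $\sigma_k=\sigma\sqrt{v_k}$ and
\begin{equation}\label{eq:extend}
y_k=(1-\alpha_k)\Big(\xi_p+\sum_{p'}A_{pp'}g_{p'}\Big)+\alpha_kw+\sigma a_2^kG_2+\sum_lB_{kl}g_l .
\end{equation}
The solution at the old indices does not change. Put $s_k=s/P$ for type 1 and $s_k=s/(P^2\theta)$ for type 2. Return
\[
\sum_kc_k\,\Mean_j(k,s_k)-s_0G_2,
\]
topped up. This is possible because $s_0\le s/2$ and $|c_k|s_k\le s/P$.

\paragraph{The recursion is well defined.}
When $\Cen_j$ calls $\Mean_j$, we have $u'=u=\log(2^{-I_0}P_1/2N)\ge100\log P$, provided $C_1$ is large. In a nested call neither $u$ nor $u'$ decreases. More precisely:
\begin{itemize}
\item For type 1, $\sigma_k\le2b\sigma$. So both $u$ and $\log(\lambda_*/\sigma^2)$ grow by at least $u'/10-\log(2P)\ge u'/20$.
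\item For type 2, $\sigma_k\le\sigma$, and $u$ grows by at least $u/2-2\log P\ge u/20$.
\end{itemize}
Thus $uu'$ grows by a factor at least $1.05$. So at most $I_0$ extensions are nested at one level.

In a call with $u<20\Lambda$ we have $d^{-2}\le b\le P^{-10}$, $\theta\le b^5$ and
\[
n\sigma^2\le2\lambda_*e^{-u/2}+\lambda_*e^{-u'}\le3\lambda_*b^5 .
\]
So Lemma~\ref{lem:mean} applies, and $|B_{kl}|\le\lambda_*b\le\lambda_*\min\{1,\sigma_k/\sigma_l\}$. By part (a) of that lemma, \eqref{eq:extend} turns a system with parameter $\lambda\ge\lambda_*$ into one with parameter $2\lambda$. It adds at most $P$ indices. Since $\lambda_j\le\lambda_*$, every call of $\Cen_{j-1}$ is made on a system of level $j-1$.

A call of $\Cen_j$ leads to at most $NP^{I_0+1}$ calls of $\Mean_j$. Each makes one call of $\Cen_{j-1}$ and at most one query. So $\Cen_j$ makes at most $P_1^j$ queries.

\paragraph{Accuracy.}
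We claim that $\Cen_j$ has $W_2$ error at most $\eps_jR$, where $\eps_j=e^{-j\ell/2}+d^{-18}$. For $j=0$ the error is at most $CN\lambda_0R\le R$.

Assume the claim for $j-1$. We show that a call $\Mean_j(p,s)$ with at most $i$ nested extensions has error at most
\begin{equation}\label{eq:meanerr}
(C_2P)^{i+1}(\eps_{j-1}+d^{-20}s)R,
\end{equation}
for a large constant $C_2$. If $u\ge20\Lambda$, then $\sigma\le d^{-20}s$ and $\|\nabla U(w)-g_p\|_2\le C(\sigma+\eps_{j-1})R$, as required.

Otherwise we make two replacements. First, condition on $(w,G_2)$ and replace the nested calls by their exact Gaussian laws. We have $|c_k|\le1$ and $|c_k|s_k\le s$, and the value of $R$ for the extended system has $L^2$ norm at most $CR$. By induction on $i$, this costs at most $CP(C_2P)^i(\eps_{j-1}+d^{-20}s)R$. Second, replace $w$ by $y_p+q\sigma G_1$. Since $\sum c_kg_k$ is $2LP$-Lipschitz in $w$, this costs at most $2LP\eps_{j-1}R$. Now \eqref{eq:extend} is the system of Lemma~\ref{lem:mean}(c) with $x=y_p$, whose error is at most $d^{-18}$. This proves \eqref{eq:meanerr}.

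The calls made by $\Cen_j$ have $s\le1/\lambda_J\le d$. So its error is at most
\[
2N\lambda_j(C_2P)^{I_0+1}\eps_{j-1}R\le e^{-\ell/2}\eps_{j-1}R\le\eps_jR .
\]
This proves the claim. In particular $\eps_J\le2d^{-18}$.

\paragraph{From means to samples.}
Given $x$ and $\sigma^2\le\eta$, run \eqref{eq:flow} from $0$ to $(1/2,0)$, and write $g(t)=\sigma^{-1}M_1$ along it. Let
\[
x'=x+\frac\sigma8\Big(G_1-\sigma\int_0^{1/2}g(t)\,dt\Big)+\frac{\sqrt3\,\sigma}8G',
\]
with $G'$ another independent standard Gaussian. The bracket has the first marginal of $\nu_{(1/2,0)}$ as its law. An Ornstein--Uhlenbeck step with correlation $1/2$ sends this to the first marginal of $\nu_{(1/4,0)}$. So $x'$ has density proportional to $e^{-U_{15\sigma^2/16}}$ with respect to $\cN(x,\sigma^2I/16)$. Therefore $\E\,\pi_{x',15\sigma^2/16}=\pi_{x,\sigma^2}$.

Interpolate $g$ in $t$ as in the proof of Lemma~\ref{lem:mean}. This computes the integral, with $L^2$ error $d^{-18}$, from a system with at most $P$ indices, scales in $[\sigma/2,\sigma]$ and coefficients at most $\sigma^2$. Add one index, of scale $\sqrt3\sigma/8$, for the part of $x'$ that does not involve $G'$. The resulting system has parameter $5\eta$, hence level $J$. Given $G_1$, one call of $\Cen_J$ thus samples $x'$, with total $W_2$ error $Cd^{-18}R(x)$.

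Start with $\sigma^2=\eta$ and repeat this stage $O(\Lambda)$ times, until $\sigma\le d^{-18}$. Let $x^{\rm out}$ be the last center. Each stage multiplies the $L^2$ norm of $R$ at the center by at most $1+C\sigma$. By \eqref{eq:stab} the errors of the stages add. With \eqref{eq:euler} we obtain
\[
W_2(x^{\rm out},\pi_{x,\eta})\le d^{-17}R(x).
\]
The number of queries is $M=O(\Lambda P_1^J)$. This is $e^{O(\ell)}$ and at most $d^2$.

\paragraph{Depth and Lipschitz bound.}
No scalar and no branching decision above depends on $U$, $x$ or the Gaussians. So every vector is a fixed linear combination of $x$, the Gaussians and the oracle replies. Call the sum of the absolute coefficients of the replies its \emph{mass}.

The output of $\Mean_j(p,s)$ has no term in $x$, has mass at most $P^{I_0}$, and has a Gaussian part of variance $s^2$. So the output of $\Cen_j$ is $\xi_p$, plus a Gaussian of variance at most $\eta$, plus replies of mass at most $Ne^{-\ell}P^{I_0}$. Each new vector $\xi_k$ in \eqref{eq:extend} is a convex combination of $\xi_p$ and $w$, plus a Gaussian of variance at most $\eta$. Each stage adds mass at most $\eta P^{I_0+1}$ to the center. Any query point is reached by $O(\Lambda)$ of these operations. Hence the query points $w_1,\dots,w_M$ and the output have the form
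\begin{equation}\label{eq:network}
w_i=x+\Gamma_i+\sum_{i'<i}F_{ii'}\nabla U(w_{i'}),\qquad x^{\rm out}=x+\Gamma+\sum_if_i\nabla U(w_i).
\end{equation}
Here $\Gamma,\Gamma_i$ are Gaussian vectors determined by the seed, and
\[
\|\Gamma_i\|_2\le\sqrt d,\qquad L\sum_{i'}|F_{ii'}|\le e^{-\ell/2},\qquad 2L\sum_i|f_i|\le\eta^{3/4}.
\]

We now solve the equations for the $w_i$ in parallel. Start from $x+\Gamma_i$ and make $J$ simultaneous fixed-point iterations. Define $\Phi(x,\omega)$ by inserting the result in the formula for $x^{\rm out}$. This takes $J+1$ rounds. The error is at most $e^{-J\ell/2}\max_i|x+\Gamma_i|$, whose $L^2$ norm is at most $d^{-20}\sqrt M\,R(x)$. This proves (i). Every iterate of every $w_i$ is $2$-Lipschitz in $x$, so the bound on $\sum|f_i|$ gives (ii). \qed

\end{document}
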